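# The sharp approximation threshold for convex quadratics over orthonormal frames, and the best constant in the noncommutative Khintchine inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximization of a positive semidefinite quadratic form over real matrices with orthonormal columns, also known as the real little noncommutative Grothendieck problem. Factors above $1/2$ are known to be NP-hard, while the best previous guarantee was $1/(2\sqrt2)\approx0.354$. We give a randomized polynomial-time algorithm with factor exactly $1/2$. It solves a concave relaxation over covariance matrices of trace one and then draws Gaussian samples. A covariance of rank $r$ gives the factor $(r+1)/(2r)$, which is best possible for every odd $r$. The analysis also determines the best constant in the noncommutative $L_1$ Khintchine inequality for random signs, which Haagerup and Musat had placed between $1/\sqrt3$ and $1/\sqrt2$. The constant is $1/\sqrt2$, for matrices and for the predual of every von Neumann algebra.

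**Keywords.** Approximation algorithms · Stiefel manifold · Gaussian rounding · Noncommutative Grothendieck inequality · Noncommutative Khintchine inequality

## 1 Introduction

A Gaussian sample from a semidefinite relaxation satisfies orthogonality constraints only on average. A single sample can have a kernel of nearly half the dimension. How much is lost in restoring the constraints depends on how small the trace norm of such a sample can be.

Let $A_1,\ldots,A_n$ be real $m\times k$ matrices. We consider the problem

$$
\text{maximize}\quad \sum_{i=1}^n\bigl(\operatorname{tr}A_i^{T}P\bigr)^2
\qquad\text{subject to}\quad P^{T}P=I_k .
$$

Every positive semidefinite quadratic form in the entries of $P$ has this shape. Examples include the heterogeneous principal-component objective $\sum_j p_j^TC_jp_j$ with $C_j\succeq0$, and the generalized orthogonal Procrustes problem. Diagonal data give positive semidefinite maximization over sign vectors.

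For Hermitian forms over complex frames, the optimal approximation factor is $1/2$ [3, 14]. The algorithm relies on a complex Gaussian having fourth moment $2$. A real Gaussian has fourth moment $3$, and the real threshold has been known only to lie between $1/(2\sqrt2)$ and $1/2$. The same difference in fourth moments left open the best constant in the noncommutative Khintchine inequality for random signs [10].

We settle both questions. The real approximation threshold is $1/2$, and the Khintchine constant is $1/\sqrt2$.

The two results share one argument, which uses no fourth moments. The modulus $|F(\xi)|$ of a random Hermitian sum $F(\xi)=\sum_i\xi_iF_i$ is an even function of $\xi$. A spectral-gap estimate therefore bounds the Frobenius norm of $\mathbb E|F(\xi)|$ from below. If the Khintchine inequality failed, the optimality conditions for a suitably chosen counterexample would bound the same norm from above, and the two bounds would be incompatible.

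### 1.1 Relation to earlier work

**Trace-one relaxations and Gaussian rounding.** Our algorithm resembles the scheme that Peregudin [17] uses for power means of determinant scores. He extends the score to a concave function on the positive semidefinite matrices of trace one, exact at feasible points. He then rounds with ordinary Gaussians and proves a rank-dependent factor whose surplus over its limit absorbs numerical error. His analysis rests on Gaussian determinant moments and does not treat quadratic frame objectives. We write and round the usual semidefinite relaxation in his trace-one form, and use the surplus as he does. Our factor comes from a different moment inequality.

**Quadratic objectives under orthogonality constraints.** Nesterov [16] obtained $2/\pi$ for sign vectors. Nemirovski [15] introduced the semidefinite relaxation for orthogonality constraints, and So [19] proved a logarithmic guarantee for it; see also Burer and Park [4]. Naor, Regev and Vidick [14] made Haagerup's inequality [7] algorithmic. Up to an arbitrarily small loss, their factors are $1/2$ over $\mathbb C$ and $1/(2\sqrt2)$ in the real and Hermitian settings, for all bilinear forms.

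Cory-Wright and Pauphilet [5] obtain $1/3$ for our problem by Gaussian polar rounding. Bandeira, Kennedy and Singer [2] obtain larger factors for the subclass of positive semidefinite objectives $\sum_{i,j}\operatorname{tr}(C_{ij}^TO_iO_j^T)$. The hardness half of our threshold is due to Briët, Regev and Saket [3]. Our contribution is the matching algorithm.

**Khintchine constants.** Szarek [20] found the scalar constant $1/\sqrt2$. Latała and Oleszkiewicz [12] proved that it also compares the first and second moments of a random-sign sum in any normed space. The use of the spectral gap on even functions is their idea; see also [11]. Their theorem compares two moments of one norm, so it does not give the row-and-column bound required here.

That bound is due to Lust-Piquard and Pisier [13]. Haagerup and Musat [10] proved it with the sharp constant $1/\sqrt2$ for complex Gaussian and Steinhaus variables, and with $1/\sqrt3$ for signs. Pisier's survey [18] describes this history. Our extremal examples are those of Haagerup and Itoh [8].

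**Organization.** Section 2 sets up the problem and Section 3 states the two main theorems. Section 4 gives the relaxation and its rounding, and Section 5 gives the matching examples and hardness. Section 6 derives consequences. Appendices A–C contain the proof of the moment inequality, the numerical analysis, and the extension to von Neumann algebras.

## 2 Notation and problem formulation

### 2.1 Notation

Matrices have entries in $\mathbb F=\mathbb R$ or $\mathbb C$, and $\langle A,B\rangle:=\operatorname{Re}\operatorname{tr}A^*B$. The operator, Frobenius and trace norms are $\|\cdot\|_{\rm op}$, $\|\cdot\|_{\rm F}$ and $\|\cdot\|_1$. Vector norms are Euclidean. A Hermitian matrix $A=A_+-A_-$ has modulus $|A|:=A_++A_-$.

For $m\ge k$, a *frame* is an element of $\operatorname{St}(m,k):=\{P\in\mathbb F^{m\times k}:P^*P=I_k\}$. The singular value decomposition gives

$$
\|B\|_1=\max_{\|Y\|_{\rm op}\le1}\langle B,Y\rangle=\max_{P\in\operatorname{St}(m,k)}\langle B,P\rangle .
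$$

We call any maximizing frame a *polar factor* of $B$.

For tuples $F=(F_1,\ldots,F_r)$ and $Y=(Y_1,\ldots,Y_r)$, and for $\xi\in\mathbb R^r$, write

$$
\langle F,Y\rangle:=\sum_i\langle F_i,Y_i\rangle,\qquad F(\xi):=\sum_i\xi_iF_i .
$$

A tuple $Y$ is *admissible* if

$$
\sum_iY_i^*Y_i\preceq I,\qquad \sum_iY_iY_i^*\preceq I. \tag{2.1}
$$

The row-and-column norm is

$$
\|F\|_{RC}:=\max_{Y\text{ admissible}}\langle F,Y\rangle. \tag{2.2}
$$

By duality, it equals the infimum of $\operatorname{tr}(\sum_iB_i^*B_i)^{1/2}+\operatorname{tr}(\sum_iC_iC_i^*)^{1/2}$ over all decompositions $F_i=B_i+C_i$. That is the form used in [10, 13]. We need only (2.2).

Three random vectors in $\mathbb R^r$ occur: a vector $\varepsilon$ of independent uniform signs, a standard Gaussian $g$, and a uniform point $\theta$ on the sphere of radius $\sqrt r$. Each has identity covariance. Finally, put

$$
\alpha_r:=\frac{r+1}{2r}.
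$$

### 2.2 Quadratic values and trace-norm scores

Given $A_1,\ldots,A_n\in\mathbb F^{m\times k}$, define

$$
L(x):=\sum_ix_iA_i\quad(x\in\mathbb R^n),\qquad
T(P):=(\langle A_i,P\rangle)_{i=1}^n,\qquad q(P):=\|T(P)\|^2 .
$$

Since $\langle L(x),P\rangle=x\cdot T(P)$, exchanging two maxima gives

$$
\operatorname{OPT}:=\max_{P\in\operatorname{St}(m,k)}q(P)=\max_{\|x\|=1}\|L(x)\|_1^2. \tag{2.3}
$$

We call $\|L(x)\|_1$ the *score* of $x$. If $x\ne0$ and $P$ is a polar factor of $L(x)$, then

$$
q(P)\ge\|L(x)\|_1^2/\|x\|^2. \tag{2.4}
$$

### 2.3 Input, output, and guarantees

In computational statements, $\mathbb F=\mathbb R$, the $A_i$ are rational, and $n,m,k$ are part of the input. The output is an exactly feasible rational frame. An algorithm has factor $\rho$ if its output satisfies $q(P)\ge\rho\operatorname{OPT}$ with probability at least $2/3$.

A form given by a rational positive semidefinite matrix can be converted to this format in polynomial time. Take an $LDL^T$ factorization. Then write each positive pivot $a/b=ab/b^2$ as a sum of rational squares, using the binary expansion of $ab$.

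## 3 Sharp approximation guarantees

### 3.1 The computational threshold

**Theorem 3.1 (Sharp threshold).** For problem (2.3) over $\mathbb R$:

1. A randomized algorithm attains the factor $1/2$ in time polynomial in the input bit length.
2. For every fixed $\rho>1/2$, attaining the factor $\rho$ is NP-hard, even when $m=k$.

Part 1 is proved in Appendix B. Part 2 follows from [3], as explained in Section 5.2. Thus $1/2$ is the optimal factor unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

### 3.2 The underlying moment inequality

**Theorem 3.2 (Sharp noncommutative Khintchine inequality).** Let $F_1,\ldots,F_r$ be real or complex matrices of a common size. Then

$$
\mathbb E\|F(\varepsilon)\|_1\ge\frac{\|F\|_{RC}}{\sqrt2},\qquad
\mathbb E\|F(g)\|_1\ge\frac{\|F\|_{RC}}{\sqrt2}, \tag{3.1}
$$

and

$$
\mathbb E\|F(\theta)\|_1\ge\sqrt{\alpha_r}\,\|F\|_{RC}. \tag{3.2}
$$

Neither constant in (3.1) can be increased uniformly in $r$. The constant in (3.2) is optimal for every odd $r$.

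The inequalities are proved in Appendix A, and their sharpness in Section 5.1.

**Table 1.** Optimal constants before and after this paper.

| Quantity | Previously known range | Value |
|---|---|---|
| Approximation threshold over real frames | $[1/(2\sqrt2),\,1/2]$ [3, 14] | $1/2$ |
| Worst ratio of relaxation to optimum | $[2,\,2\sqrt2]$ [8, 14] | $2$ |
| $L_1$ Khintchine constant for signs | $[1/\sqrt3,\,1/\sqrt2]$ [10] | $1/\sqrt2$ |

## 4 The trace-norm relaxation and Gaussian rounding

By (2.3), it suffices to find a unit vector of large score. We replace its projector $xx^T$ by a covariance matrix, sample a vector with that covariance, and recover a frame through (2.4).

### 4.1 A concave relaxed score

Let $\mathcal T_n$ be the set of real positive semidefinite $n\times n$ matrices of trace one. For $X=\sum_{j=1}^rv_jv_j^T\in\mathcal T_n$, define

$$
f(X):=\bigl\|(L(v_1),\ldots,L(v_r))\bigr\|_{RC}. \tag{4.1}
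$$

This does not depend on the factorization. Appending zero vectors leaves (2.2) unchanged. Two factorizations of equal length differ by a real orthogonal mixing of the vectors, and such a mixing preserves (2.1).

**Lemma 4.1.** The function $f$ is concave, and $f(xx^T)=\|L(x)\|_1$ for every unit vector $x$. Moreover,

$$
S^\star:=\max_{X\in\mathcal T_n}f(X)^2=\max_{Y\text{ admissible}}\ \sum_jq(Y_j), \tag{4.2}
$$

where $Y$ may have any finite length. In particular, $S^\star\ge\operatorname{OPT}$.

*Proof.* A one-term tuple is admissible exactly when its term is a contraction. This gives the value at $xx^T$.

For concavity, take factorizations of $X$ and $X'$, together with tuples attaining (2.2). Multiply the vectors and the tuple for $X$ by $\sqrt t$, multiply those for $X'$ by $\sqrt{1-t}$, and concatenate. The new tuple is admissible. It shows that $f(tX+(1-t)X')\ge tf(X)+(1-t)f(X')$.

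For (4.2), Cauchy–Schwarz and $\sum_j\|v_j\|^2=1$ give

$$
\sum_j\langle L(v_j),Y_j\rangle=\sum_jv_j\cdot T(Y_j)\le\Bigl(\sum_jq(Y_j)\Bigr)^{1/2}.
$$

Conversely, suppose $Y$ is admissible and $s:=\sum_jq(Y_j)>0$. The vectors

$$
v_j:=T(Y_j)/\sqrt s \tag{4.3}
$$

define a matrix $X\in\mathcal T_n$ with $f(X)\ge\sqrt s$. ∎

The right side of (4.2) is the usual semidefinite relaxation. Its objective and both constraints are linear in $W:=\sum_j\operatorname{vec}(Y_j)\operatorname{vec}(Y_j)^T$, where $\operatorname{vec}$ lists real coordinates.

**Why both constraints are needed.** Take $A_i=e_1e_i^T$ for $1\le i\le k$. Then $\operatorname{OPT}=1$. The tuple $Y_i=A_i$ satisfies the first constraint in (2.1) and has value $k$.

### 4.2 The finite-rank rounding factor

**Theorem 4.2 (Gaussian rounding).** Let $X\in\mathcal T_n$ have rank at most $r$, and let $z$ be a centered Gaussian vector with covariance $X$. Then

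$$
\mathbb E\|L(z)\|_1\ge\sqrt{\alpha_r}\,f(X)\,\mathbb E\|z\|. \tag{4.4}
$$

For some realization of $z$, every polar factor $P$ of $L(z)$ satisfies $q(P)\ge\alpha_rf(X)^2$. Consequently

$$
\alpha_nS^\star\le\operatorname{OPT}\le S^\star. \tag{4.5}
$$

*Proof.* Write $X=\sum_{j=1}^rv_jv_j^T$ and $z=\sum_jg_jv_j$. Then $z=Ry$, where $R:=\|g\|/\sqrt r$ is independent of $y:=\sum_j\theta_jv_j$.

By (3.2), $\mathbb E\|L(y)\|_1\ge\sqrt{\alpha_r}f(X)$. Also $\mathbb E\|y\|\le(\operatorname{tr}X)^{1/2}=1$. Multiplying by $\mathbb ER$ gives (4.4).

Since $z\ne0$ almost surely, some nonzero realization has $\|L(z)\|_1\ge\sqrt{\alpha_r}f(X)\|z\|$. Now apply (2.4). Taking an optimal $X$ and $r=n$ gives (4.5). ∎

### 4.3 The algorithm

1. Solve the semidefinite program (4.2) approximately and form the vectors (4.3).
2. Sample $z=\sum_jg_jv_j$ and compute a polar factor of $L(z)$.
3. Run step 2 independently $32(mk)^2$ times and output the frame of largest value.

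The matrix $L(z)$ is a positive multiple of the gradient of $q$ at the Gaussian matrix $\sum_jg_jY_j$. The algorithm therefore takes the polar factor of the gradient at a sample, rather than of the sample itself.

## 5 Matching gaps and computational hardness

### 5.1 Equality at every odd rank

The following example is the real form of the one in [8].

**Proposition 5.1.** For every odd $r$, some nonzero integer tuple gives equality in (3.2). With $n=r$, the same tuple gives equality in the first inequality of (4.5).

*Proof.* Let $r=2\ell+1$. Define $A_i:\Lambda^\ell\mathbb R^r\to\Lambda^{\ell+1}\mathbb R^r$ by $A_i\omega:=e_i\wedge\omega$. Counting indices in the standard bases gives

$$
\sum_iA_i^TA_i=(\ell+1)I,\qquad \sum_iA_iA_i^T=(\ell+1)I .
$$

Hence $Y_i:=A_i/\sqrt{\ell+1}$ is admissible.

For a unit vector $x$, the map $\omega\mapsto x\wedge\omega$ is a partial isometry of rank $h:=\binom{r-1}{\ell}$. To see this, extend $x$ to an orthonormal basis. It follows that $\|L(x)\|_1=h\|x\|$ for all $x$, and that $\langle A_i,A_j\rangle=h\delta_{ij}$. Therefore

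$$
\|A(\theta)\|_1=h\sqrt r,\qquad
\|A\|_{RC}\ge\frac{rh}{\sqrt{\ell+1}},\qquad
\operatorname{OPT}=h^2,\qquad
S^\star\ge\frac{rh^2}{\ell+1}.
$$

Since $\alpha_r=(\ell+1)/r$, both claims follow. ∎

In this example, both expectations in (3.1) are at most $h\sqrt r$. Letting $r\to\infty$ proves the remaining sharpness assertion in Theorem 3.2.

### 5.2 Hardness over real frames

Briët, Regev and Saket [3, Theorem 1.2] prove the following. For every fixed $\eta>0$, it is NP-hard to approximate $\max_{\|x\|=1}\|\mathcal L(x)\|_1$ within a factor greater than $1/\sqrt2+\eta$, given a linear map $\mathcal L:\mathbb C^n\to\mathbb C^{d\times d}$.

Identify $\mathbb C^n$ with $\mathbb R^{2n}$, and replace each output $B+iC$ by $\left(\begin{smallmatrix}B&-C\\ C&B\end{smallmatrix}\right)$. This doubles the multiplicity of every singular value, so it doubles the trace norm. By (2.3), a factor $\rho$ over $\operatorname{St}(2d,2d)$ gives a factor $\sqrt\rho$ for the norm of $\mathcal L$. This is part 2 of Theorem 3.1.

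## 6 Consequences

### 6.1 Other orthogonality constraints

**Corollary 6.1.** The factor $1/2$ is attainable in randomized polynomial time for sums of squares of affine functions over any product of real Stiefel manifolds. The factor $1/\sqrt2$ is attainable for $\max_{\|x\|=1}\|L(x)\|_1$, where $L$ is a real-linear map into real, complex or Hermitian matrices. In each case, every larger constant is NP-hard.

*Proof.* For a product, place the coefficient matrices in diagonal blocks and choose polar factors block by block. A constant term is absorbed by one extra factor $\operatorname{St}(1,1)=\{\pm1\}$. If that factor is returned as $-1$, negate all blocks.

For the norm problem, pass to real matrices as in Section 5.2. From the output frame $P$, take $x:=T(P)$, which satisfies $\|L(x)\|_1\ge\|x\|\sqrt{q(P)}$.

Hardness follows from Theorem 3.1. In the Hermitian case, use the dilation $B\mapsto\left(\begin{smallmatrix}0&B\\ B^*&0\end{smallmatrix}\right)$. ∎

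### 6.2 The real little Grothendieck inequality

**Corollary 6.2.** Let $T:\mathbb F^{m\times k}\to\mathbb R^n$ be real-linear, with $\|T(Z)\|\le\|Z\|_{\rm op}$ for all $Z$. There are $R,S\succeq0$ with $\operatorname{tr}R+\operatorname{tr}S\le2n/(n+1)$ such that

$$
\|T(Z)\|^2\le\operatorname{tr}(RZZ^*)+\operatorname{tr}(SZ^*Z)\qquad\text{for all }Z.
$$

The constant $2n/(n+1)$ is optimal for every odd $n$.

*Proof.* By transposition, assume $m\ge k$. Minimizing $\operatorname{tr}R+\operatorname{tr}S$ under the displayed condition is the dual of (4.2). That program is bounded and strictly feasible, so the minimum is attained and equals $S^\star$. Apply (4.5) and Proposition 5.1. ∎

These results concern positive semidefinite forms. We do not determine the constant for arbitrary real bilinear forms, which lies between $2$ and $2\sqrt2$ [14].

### 6.3 Arbitrary von Neumann algebras

**Theorem 6.3.** Let $\mathcal M$ be a von Neumann algebra, and let $Y_1,\ldots,Y_r\in\mathcal M$ satisfy (2.1). There is a function $U$ from $\{\pm1\}^r$ to the unit ball of $\mathcal M$ such that

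$$
\mathbb E[\varepsilon_iU(\varepsilon)]=Y_i/\sqrt2\qquad(1\le i\le r).
$$

Hence, for all $\varphi_1,\ldots,\varphi_r$ in the predual of $\mathcal M$,

$$
\mathbb E\Bigl\|\sum_i\varepsilon_i\varphi_i\Bigr\|\ge\frac1{\sqrt2}\sup_{Y\text{ admissible}}\Bigl|\sum_i\varphi_i(Y_i)\Bigr| .
$$

The proof is in Appendix C.

## A The sharp moment inequality

We first treat Hermitian tuples, for which admissibility means $\sum_iY_i^2\preceq I$. Throughout this appendix, the pair $(\xi,\alpha)$ is either $(\varepsilon,1/2)$ or $(\theta,\alpha_r)$.

### A.1 The mean of the modulus

For Hermitian $A$ and $B$,

$$
\bigl\||A|-|B|\bigr\|_{\rm F}\le\|A-B\|_{\rm F}. \tag{A.1}
$$

This is the self-adjoint case of the Araki–Yamagami inequality [1]. It holds because the difference between the squares of the two sides is

$$
2\operatorname{tr}(|A||B|-AB)=4\operatorname{tr}(A_+B_-+A_-B_+)\ge0 .
$$

**Lemma A.1.** For Hermitian $F_1,\ldots,F_r$,

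$$
\bigl\|\,\mathbb E|F(\xi)|\,\bigr\|_{\rm F}^2\ge\alpha V,\qquad V:=\sum_i\|F_i\|_{\rm F}^2 .
$$

*Proof.* *Random signs.* Let $H(\varepsilon):=|F(\varepsilon)|$, with Fourier–Walsh coefficients $\widehat H(S)$. Parseval's identity gives

$$
\sum_S\|\widehat H(S)\|_{\rm F}^2=\mathbb E\|F(\varepsilon)\|_{\rm F}^2=V .
$$

Let $\varepsilon^{(i)}$ be $\varepsilon$ with coordinate $i$ negated. By (A.1),

$$
\sum_S|S|\,\|\widehat H(S)\|_{\rm F}^2
=\frac14\sum_i\mathbb E\bigl\|H(\varepsilon)-H(\varepsilon^{(i)})\bigr\|_{\rm F}^2\le V .
$$

The function $H$ is even, so $\widehat H(S)=0$ whenever $|S|=1$. The nonempty sets therefore carry weight at most $V/2$. Hence $\|\mathbb EH\|_{\rm F}^2=\|\widehat H(\varnothing)\|_{\rm F}^2\ge V/2$.

*The sphere.* For $r=1$ the modulus is constant and equality holds. Let $r\ge2$, let $u$ be uniform on the unit sphere, and put $H(u):=|F(u)|$. Then $\mathbb E\|H\|_{\rm F}^2=V/r$.

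By (A.1), $H$ is Lipschitz. At almost every $u$, its derivative in a tangent direction $w$ satisfies $\|\partial_wH\|_{\rm F}\le\|F(w)\|_{\rm F}$. The sum of $\|F(w)\|_{\rm F}^2$ over any orthonormal basis of $\mathbb R^r$ equals $V$. Summing over an orthonormal basis of $u^\perp$ thus gives

$$
\mathbb E\|\nabla H\|^2\le V-\mathbb E\|F(u)\|_{\rm F}^2=\frac{r-1}{r}\,V .
$$

Spherical harmonics of degree $j$ have Laplace eigenvalue $j(j+r-2)$. Since $H$ is even, $H-\mathbb EH$ involves only degrees $j\ge2$, whose eigenvalues are at least $2r$. Hence

$$
\|\mathbb EH\|_{\rm F}^2=\frac Vr-\mathbb E\|H-\mathbb EH\|_{\rm F}^2
\ge\frac Vr-\frac{r-1}{2r^2}\,V=\frac{\alpha_rV}{r}.
$$

Setting $\theta=\sqrt r\,u$ completes the proof. ∎

### A.2 Excluding a counterexample

Lemma A.1 bounds the Frobenius norm of the mean modulus, whereas Theorem 3.2 concerns its trace. We connect the two by applying the lemma at the minimizer of a penalized problem.

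**Lemma A.2.** Let $Y$ be an admissible Hermitian tuple, and let $0<a<\sqrt\alpha$. There is a measurable Hermitian-valued function $U(\xi)$ with $\|U(\xi)\|_{\rm op}\le1$ and $\mathbb E[\xi_iU(\xi)]=aY_i$ for every $i$.

*Proof.* *Step 1: minimize.* On Hermitian tuples, define

$$
N(G):=\mathbb E\|G(\xi)\|_1,\qquad
J(G):=N(G)-a\langle Y,G\rangle+\tfrac12\langle G,G\rangle .
$$

The function $J$ is continuous and coercive, so it has a minimizer $F$. Put $Z:=aY-F$. For every $G$ and every $t>0$, the triangle inequality for $N$ gives

$$
0\le J(F+tG)-J(F)\le t\bigl(N(G)-\langle Z,G\rangle\bigr)+\tfrac{t^2}2\langle G,G\rangle .
$$

Divide by $t$ and let $t\downarrow0$. Also differentiate $t\mapsto J(tF)$ at its minimum $t=1$. These two operations give

$$
\langle Z,G\rangle\le N(G)\quad\text{for all }G,\qquad \langle Z,F\rangle=N(F). \tag{A.2}
$$

*Step 2: represent $Z$ by contractions.* Consider the real space of integrable Hermitian-valued functions of $\xi$, with norm $\mathbb E\|\cdot\|_1$. The functions $G(\xi)$ form a subspace, and each determines its tuple through $G_i=\mathbb E[\xi_iG(\xi)]$.

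By (A.2), the functional $G(\xi)\mapsto\langle Z,G\rangle$ has norm at most one on this subspace. Extend it by the Hahn–Banach theorem. The extension is represented by a Hermitian-valued function $U$ with

$$
\|U(\xi)\|_{\rm op}\le1,\qquad \mathbb E[\xi_iU(\xi)]=Z_i. \tag{A.3}
$$

It remains to show that $F=0$, since then $Z=aY$.

*Step 3: identify the mean modulus.* The equality in (A.2) says that

$$
\|F(\xi)\|_1-\operatorname{tr}U(\xi)F(\xi)
=\operatorname{tr}\bigl[(I-U(\xi))F(\xi)_+\bigr]+\operatorname{tr}\bigl[(I+U(\xi))F(\xi)_-\bigr]
$$

has expectation zero. Each term on the right is the trace of a product of two positive semidefinite matrices. Both terms therefore vanish almost surely, and so do both products. Thus $U(\xi)F(\xi)=|F(\xi)|$ almost surely.

Put $M:=\mathbb E|F(\xi)|$. Taking expectations and using (A.3) gives $M=\sum_iZ_iF_i$, that is,

$$
M+\sum_iF_i^2=a\sum_iY_iF_i. \tag{A.4}
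$$

*Step 4: compare Frobenius norms.* Let $V:=\sum_i\|F_i\|_{\rm F}^2$. Multiply (A.4) by $M$ and take the trace. Since $M\succeq0$, we have $\operatorname{tr}MF_i^2\ge0$. Cauchy–Schwarz and $\sum_iY_i^2\preceq I$ then give

$$
\|M\|_{\rm F}^2\le a\sum_i\langle Y_iM,F_i\rangle
\le a\Bigl(\sum_i\|Y_iM\|_{\rm F}^2\Bigr)^{1/2}\sqrt V
\le a\|M\|_{\rm F}\sqrt V .
$$

So $\|M\|_{\rm F}^2\le a^2V$. Lemma A.1 gives $\|M\|_{\rm F}^2\ge\alpha V$. Since $a^2<\alpha$, it follows that $V=0$, and hence $F=0$. ∎

### A.3 Proof of Theorem 3.2

Let $F$ and $Y$ be Hermitian tuples, with $Y$ admissible. For $0<a<\sqrt\alpha$, take $U$ from Lemma A.2. Then

$$
a\langle F,Y\rangle=\mathbb E\operatorname{tr}U(\xi)F(\xi)\le\mathbb E\|F(\xi)\|_1 .
$$

Let $a\uparrow\sqrt\alpha$.

For general $F$ and admissible $Y$, apply this inequality to the Hermitian matrices

$$
\begin{pmatrix}0&F_i\\ F_i^*&0\end{pmatrix},\qquad
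\begin{pmatrix}0&Y_i\\ Y_i^*&0\end{pmatrix}.
$$

The second tuple is admissible by (2.1). The pairing and the trace norm both double. Maximizing over $Y$ proves (3.2) and the first inequality in (3.1).

For Gaussians, put $\gamma_r:=\mathbb E\|g\|=\sqrt2\,\Gamma(\frac{r+1}2)/\Gamma(\frac r2)$. We have $\gamma_r\gamma_{r+1}=r$ and $\gamma_{r+1}\le\sqrt{r+1}$, so $\gamma_r^2\ge r^2/(r+1)$. The length and direction of $g$ are independent, and therefore

$$
\mathbb E\|F(g)\|_1=\frac{\gamma_r}{\sqrt r}\,\mathbb E\|F(\theta)\|_1
\ge\sqrt{\frac r{r+1}\cdot\frac{r+1}{2r}}\;\|F\|_{RC}=\frac{\|F\|_{RC}}{\sqrt2}.
$$

Sharpness was shown in Section 5.1. ∎

## B The algorithm and numerical precision

We prove part 1 of Theorem 3.1. Assume that some $A_i$ is nonzero, since otherwise every frame is optimal. Put $r:=mk$. The bounds

$$
\max_i\|A_i\|_{\rm F}^2\le\operatorname{OPT}\le S^\star\le k\sum_i\|A_i\|_{\rm F}^2
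$$

convert the relative tolerances below into absolute tolerances of polynomial bit length.

### B.1 Success from an approximate optimum

In the variable $W$, the feasible set of (4.2) satisfies $\operatorname{tr}W\le k$. It also contains a ball of inverse-polynomial radius about $I_r/(2m)$. The ellipsoid method [6] therefore finds, in polynomial time, a feasible rational $W$ of value

$$
s\ge\Bigl(1-\frac1{8r}\Bigr)S^\star\ge\Bigl(1-\frac1{8r}\Bigr)\operatorname{OPT}.
$$

Reshape the columns of $W^{1/2}$ into matrices $Y_1,\ldots,Y_r$, and define $v_j$ by (4.3). Put $y:=\sum_j\theta_jv_j$, where $\theta:=\sqrt r\,g/\|g\|$. This vector has the same direction as the Gaussian sample in Section 4.3.

We have $\mathbb E\|y\|^2=1$ and $\|y\|^2\le r$. By (3.2) and Jensen's inequality, $\mathbb E\|L(y)\|_1^2\ge\alpha_rs$. Consider the random variable

$$
D:=\|L(y)\|_1^2-\Bigl(\frac12+\frac1{4r}\Bigr)s\|y\|^2 .
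$$

It satisfies $\mathbb ED\ge s/(4r)$ and $D\le\operatorname{OPT}\|y\|^2\le2rs$. Hence the event $E:=\{D\ge s/(8r)\}$ has probability at least $1/(16r^2)$.

On $E$, we have $\|y\|^2\ge1/(16r)$ and

$$
\frac{\|L(y)\|_1^2}{\|y\|^2}
\ge\Bigl(\frac12+\frac1{4r}\Bigr)\Bigl(1-\frac1{8r}\Bigr)\operatorname{OPT}
\ge\Bigl(\frac12+\frac1{8r}\Bigr)\operatorname{OPT}
\ge\Bigl(\frac1{\sqrt2}+\frac1{16r}\Bigr)^2\operatorname{OPT}. \tag{B.1}
$$

The probability that none of $32r^2$ independent samples lies in $E$ is at most $e^{-2}<1/6$.

### B.2 Rational samples and rational frames

Put $\delta:=1/(48r)$. For each sample, compute a rational $\widetilde y$ with $\|\widetilde y-y\|\le\delta/(4\sqrt r)$. This needs only polynomially many bits of $W^{1/2}$ and of the Gaussian coordinates, unless some $\|g\|$ is exponentially large or small. Choose those cutoffs so that the exceptions have total probability at most $1/6$. On $E$, the error is at most $\delta\|y\|$.

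Next compute a rational frame $P$ with

$$
\langle L(\widetilde y),P\rangle\ge(1-\delta)\|L(\widetilde y)\|_1. \tag{B.2}
$$

An approximate singular value decomposition gives a nearly orthonormal matrix satisfying (B.2) with a much smaller tolerance. Its Householder factorization gives $k$ reflections and a diagonal sign matrix. Round each reflection normal to a nearby rational vector $u$. The matrix $I-2uu^T/(u^Tu)$ is rational and exactly orthogonal. Multiplying out gives an exact rational frame, and polynomially many bits suffice to retain (B.2).

By (2.3), the score is Lipschitz with constant $\sqrt{\operatorname{OPT}}$. On $E$, therefore,

$$
\sqrt{q(P)}\ge(1-\delta)\frac{\|L(\widetilde y)\|_1}{\|\widetilde y\|}
\ge\frac{1-\delta}{1+\delta}\Bigl(\frac{\|L(y)\|_1}{\|y\|}-\delta\sqrt{\operatorname{OPT}}\Bigr)
\ge\frac{\|L(y)\|_1}{\|y\|}-3\delta\sqrt{\operatorname{OPT}} .
$$

By (B.1), the last expression is at least $\sqrt{\operatorname{OPT}/2}$. The candidates have rational values, so the best one can be selected exactly. The total failure probability is at most $1/3$. ∎

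## C Extension to von Neumann algebras

We prove Theorem 6.3. Call a tuple $Z$ *liftable* in $\mathcal M$ if $Z_i=\mathbb E[\varepsilon_iU(\varepsilon)]$ for some $U$ with values in the unit ball of $\mathcal M$. The liftable tuples form a weak* compact set, because the unit ball is weak* compact. Linear contractions between algebras preserve liftability.

We must show that $Y/\sqrt2$ is liftable. Using the dilation from Section A.3 in $M_2(\mathcal M)$, and taking a corner afterwards, we may assume that the $Y_i$ are self-adjoint.

*Tracial algebras.* Suppose $\mathcal M$ has a faithful normal tracial state $\tau$. In Lemmas A.1 and A.2 for signs, replace $\operatorname{tr}$ by $\tau$, and replace the trace and Frobenius norms by those of $L_1(\tau)$ and $L_2(\tau)$. Let the tuples $F$ and $G$ range over the self-adjoint part of $L_2(\tau)$.

The function $J$ is convex, continuous and coercive on a Hilbert space, so it again has a minimizer. In Step 2, the duality $L_1(\tau)^*=\mathcal M$ places $U(\varepsilon)$ in $\mathcal M$. Then (A.3) shows that $F=aY-Z$ is a tuple of bounded operators.

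Inequality (A.1), Lemma A.1 and Steps 3–4 use only Hilbert-space identities and the positivity, faithfulness and trace property of $\tau$. They therefore apply unchanged. So $aY$ is liftable for every $0<a<1/\sqrt2$, and compactness gives the endpoint.

*Algebras with a faithful normal state.* We use Haagerup's reduction theorem [9, Section 2]. It provides:

- a von Neumann algebra $\mathcal R\supseteq\mathcal M$ and a normal conditional expectation $\Phi:\mathcal R\to\mathcal M$;
- increasing subalgebras $\mathcal R_j\subseteq\mathcal R$, each with a faithful normal tracial state;
- normal conditional expectations $\Phi_j:\mathcal R\to\mathcal R_j$ such that $\Phi_j(x)\to x$ weak* for every $x\in\mathcal R$.

Kadison's inequality gives $\sum_i\Phi_j(Y_i)^2\le\Phi_j(\sum_iY_i^2)\le1$. By the tracial case, $\Phi_j(Y)/\sqrt2$ is liftable in $\mathcal R_j$, and hence in $\mathcal R$. Its weak* limit $Y/\sqrt2$ is then liftable in $\mathcal R$. Applying $\Phi$ gives a lifting in $\mathcal M$.

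*General algebras.* The support projections $e$ of normal states form an increasing net converging strongly to $1$. Each algebra $e\mathcal Me$ has a faithful normal state, and the tuple $(eY_ie)_i$ is admissible. Thus $eYe/\sqrt2$ is liftable, and a weak* limit shows that $Y/\sqrt2$ is liftable.

Finally, $\sum_i\varphi_i(Y_i)=\sqrt2\,\mathbb E\bigl[(\sum_i\varepsilon_i\varphi_i)(U(\varepsilon))\bigr]$, which gives the predual inequality. ∎
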